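\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathbb G}
\newcommand{\MM}{\mathbb M}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\title{Erd\H os-R\'enyi Graphs of Constant Average Degree:\\ Localization and Poisson Eigenvalue Spacing}
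\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the adjacency matrix of the Erd\H os-R\'enyi graph on $N$ vertices with fixed average degree $d>1$, and the adjacency operator of its local limit, the Poisson Galton-Watson tree. We prove Anderson localization (1) in the entire spectrum if $d$ is close enough to one; and (2) at all sufficiently large energies for every $d$. In both regimes the tree has pure point spectrum with exponentially decaying eigenfunctions. Near Lebesgue-typical energies, the eigenvalues of the finite graph converge to a Poisson process of positive intensity, and its eigenvectors are localized. In particular, the quantum percolation threshold is strictly larger than the classical one. Combined with the absolutely continuous spectrum found by Arras and Bordenave for large $d$, this shows that the spectral type changes both with the degree and with the energy.
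\end{abstract}

\section{Introduction}

In the Erd\H os-R\'enyi graph $\GG=G(N,d/N)$, each pair of the $N$ vertices is joined independently with probability $d/N$. Erd\H os, Knowles, Yau and Yin \cite{EKYY} proved that for $d\ge N^{2/3+\varepsilon}$ the local eigenvalue statistics of its adjacency matrix are those of the Gaussian orthogonal ensemble (GOE), in the bulk and at the edge. Both results have since been extended to $d\ge N^\varepsilon$ \cite{HLY,HY}, at the edge up to a random shift. For random regular graphs, bulk universality holds for every fixed degree $d\ge3$ \cite{HHW,OAI}. In this paper we ask where universality ends for the Erd\H os-R\'enyi graph. We work in the regime
\begin{equation}\label{regime}
d>1\ \text{ fixed},\qquad N\to\infty ,
\end{equation}
in which the graph has a giant component and converges locally to a supercritical Galton-Watson tree.

The physics literature makes two predictions about this regime. First, a giant component should not be enough to carry extended states. There should be a \emph{quantum percolation threshold} $d_q>1$, estimated to be about $1.4$, below which all states are localized and the eigenvalue statistics are Poisson \cite{Ha,EE}; see the introductions of \cite{HLY,AB}. Second, for $d>d_q$ the tails of the spectrum should remain localized \cite{FM,EE}. We prove that both localized phases exist and have Poisson statistics.

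The following was known under \eqref{regime}. The limiting density of states has a dense set of atoms, caused by finitely supported eigenvectors \cite{Sa}. It also has a continuous part for every $d>1$ \cite{BSV}, so these eigenvectors do not account for the whole spectrum. For large $d$, Arras and Bordenave \cite{AB} proved that the tree has absolutely continuous spectrum. The results closest to ours are those of Alt, Ducatez and Knowles and of Hiesmayr and McKenzie. The former established Poisson statistics at the spectral edge \cite{ADK1} and a localized phase \cite{ADK2}, for degrees that grow with $N$. The latter \cite{HM} treated the $N^{o(1)}$ extreme eigenvalues for constant $d$. In these works a localized eigenvector is attached to a vertex whose degree diverges, and such eigenvectors form a vanishing fraction of the spectrum. We work at fixed energies, where there are order $N$ eigenvalues in every interval and resonances occur at all distances.

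The main difficulty is that the disorder is discrete. Multiscale analysis \cite{FS,vDK}, the fractional moment method \cite{AM}, Minami's proof of Poisson statistics \cite{Mi}, and the theory of the Anderson model on trees \cite{AW,LL} all rely on some regularity of a random potential. For singular potentials, substitutes for this regularity were found in one dimension \cite{CKM}, near the spectral edge in Euclidean settings \cite{BK,DS}, and for strong disorder with many values \cite{Im}. In our model the Wegner estimate is false, since the density of states has atoms in every interval. Moreover, a branch of the tree acts on the rest as an energy-dependent potential, and no moment of this potential is bounded uniformly in the energy.

Our proof of localization has three ingredients. (1) A bound, uniform in the spectral parameter, on the probability that every edge of a long path is resonant. It needs no moment assumption. (2) A decoupling argument. If an eigenvector is not small at two distant vertices, we cut the path between them where the eigenvector is smallest. Each side of the cut then determines the eigenvalue, up to a short list, so precisely that the other side must be resonant. (3) A lower bound on the eigenvector at the cut, which limits the number of spectral scales that have to be considered. It follows from the integrality of the adjacency matrix.

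The elimination of double resonances goes back to \cite{FS,vDK}, and the use of quantitative unique continuation for discrete disorder to \cite{BK}. Spectral bounds from integer determinants go back to L\"uck \cite{Lu}. To show that the limiting Poisson process has positive intensity we use a theorem of Li \cite{Li} on Furstenberg measures; the idea of deriving regularity of a density of states from expansion in $\mathrm{SL}_2(\R)$ is due to Bourgain \cite{Bo}.

\section{Definitions and results}

Fix $d>1$. Let $A$ be the adjacency matrix of $\GG$, without rescaling, and let $\lambda_1,\dots,\lambda_N$ be its eigenvalues. Let $T$ be the Galton-Watson tree with root $o$ and Poisson($d$) offspring distribution. We write $|y|=\dist(o,y)$ and $T_n=\{y:|y|\le n\}$.

The adjacency operator of $T$ is almost surely essentially self-adjoint on finitely supported vectors \cite{BLS}. We denote its closure by $H$, and the spectral measure of $H$ at the basis vector $\delta_x$ by $\mu_x$. The \emph{density of states} is $\mu=\E\mu_o$, and $\varrho$ is the density of its absolutely continuous part. For an open set $\cI\subset\R$, the \emph{eigenfunction correlator} is
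\[
Q_\cI(x,y)=\sup\bigl\{|\varphi(H)_{xy}| : \varphi\text{ Borel},\ |\varphi|\le\one_\cI\bigr\}.
\]
It bounds the transition amplitude $|(e^{\ii tH}\one_\cI(H))_{xy}|$ for all times $t$.

\begin{theorem}[Localization]\label{thm:loc}
There is a constant $d_0>1$, and for each $d>d_0$ a finite $E_0(d)$, such that the following holds with
\begin{equation}\label{defI}
\cI=\R\quad\text{if }1<d\le d_0,\qquad\qquad \cI=\{E:|E|>E_0(d)\}\quad\text{if }d>d_0 .
\end{equation}
Almost surely, for every vertex $x$ of $T$,
\begin{equation}\label{dynloc}
\sum_y d^{\dist(x,y)}\,Q_\cI(x,y)<\infty .
\end{equation}
In particular, the spectrum of $H$ in $\cI$ is pure point, and the range of $\one_\cI(H)$ is spanned by exponentially decaying eigenfunctions.
\end{theorem}

The next two theorems concern the finite graph. They hold with the same set $\cI$.

\begin{theorem}[Poisson spacing]\label{thm:poisson}
We have $\varrho(E)>0$ for almost every $E\in\cI$. For every compact interval $I\subset\cI$ and every nonnegative $f\in C_c^\infty(\R)$,
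\begin{equation}\label{poisson}
\lim_{N\to\infty}\int_I\biggl|\,\E\exp\Bigl(-\sum_\alpha f\bigl(N(\lambda_\alpha-E)\bigr)\Bigr)-\exp\Bigl(-\varrho(E)\int(1-e^{-f(t)})\dd t\Bigr)\biggr|\dd E=0 .
\end{equation}
That is, the law of $\sum_\alpha\delta_{N(\lambda_\alpha-E)}$ converges, in Lebesgue measure with respect to $E$, to that of the Poisson process of intensity $\varrho(E)$.
\end{theorem}

\begin{theorem}[Eigenvectors]\label{thm:vec}
Let $I\subset\cI$ be a compact interval and let $L,\varepsilon>0$. Let $p_{N,m}(E)$ be the probability that $A$ has a normalized eigenvector $\psi$, with eigenvalue in $[E-L/N,E+L/N]$, such that $\sum_{y\in B}|\psi(y)|^2\le1-\varepsilon$ for every ball $B$ of radius $m$. Then
\[
\lim_{m\to\infty}\limsup_{N\to\infty}\int_Ip_{N,m}(E)\dd E=0 .
\]
\end{theorem}

\begin{remark}
By \cite[Theorem 1]{AB}, if $d$ is large then $\mu_o$ has a nontrivial absolutely continuous part almost surely on the event that $T$ is infinite. Let $d_q$ be the infimum of the degrees for which $H$ has absolutely continuous spectrum with positive probability. Together with Theorem \ref{thm:loc} we get
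\[
1<d_q<\infty .
\]
Moreover, for large $d$ the extended states of \cite{AB} coexist with two localized half-lines of energies.
\end{remark}

\begin{remark}
Some exceptional energies are unavoidable in Theorem \ref{thm:poisson}, since $\mu$ has a dense set of atoms. Our values of $d_0$ and $E_0(d)$ are far from optimal. We do not locate the transition, and we do not prove that it is unique.
\end{remark}

We use $C$ for constants that may depend on $d$ and on other fixed parameters, but never on $N$, on a radius or path length, or on the spectral parameter.

We end this section with a sketch of the proof of Theorem \ref{thm:loc}. Suppose that an eigenvector $\psi$ of a finite piece of $T$ has size at least $\kappa$ at both ends of a path of length $n$. Let $w$ be the minimum of $\psi(u)^2+\psi(v)^2$ over the edges $uv$ of the path. Choose $z$ near the eigenvalue with $\im z\approx w/8$. Then the Green function is large on every edge of the path. On the other hand, given the order of magnitude of $w$, either side of the minimizing edge determines $z$ up to $O(\kappa^{-2})$ choices. We take the list of choices from the shorter side. The longer side is independent of it, so that it is resonant with probability exponentially small in $n$. It remains to sum over the orders of magnitude of $w$. If $w$ is doubly exponentially small, integrality forces a much longer resonant path, and this pays for the additional scales.

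\section{Green functions on trees}

In this preliminary section we collect notation and standard tools. Consider a finite tree with adjacency matrix $H'$, and let $G=(H'-z)^{-1}$ with $\im z>0$. For an edge $uv$, the \emph{message} $g_{u\to v}$ is the $(u,u)$ entry of the Green function after the edge $uv$ has been removed. Schur's complement formula gives
\begin{equation}\label{schur}
g_{u\to v}=\frac{-1}{z+\sum_{u'\sim u,\,u'\ne v}g_{u'\to u}},\qquad
\begin{pmatrix}G_{uu}&G_{uv}\\G_{vu}&G_{vv}\end{pmatrix}=\begin{pmatrix}1/g_{u\to v}&1\\1&1/g_{v\to u}\end{pmatrix}^{-1}.
\end{equation}
Along a path $x_0,\dots,x_n$ we have
\begin{equation}\label{product}
|G_{x_0x_n}|=|G_{x_0x_0}|\prod_{k=1}^n|g_{x_k\to x_{k-1}}|\le(\im z)^{-n-1}.
\end{equation}

\begin{definition}
A complex number is \emph{large} if its modulus exceeds $1/2$. An edge is \emph{$z$-resonant} if at least one of its two messages is large. A path is $z$-resonant if all of its edges are.
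\end{definition}

If $uv$ is not resonant then the $2\times2$ matrix in \eqref{schur} has norm at most one. Hence
\begin{equation}\label{rescrit}
\im G_{uu}+\im G_{vv}>2\quad\Longrightarrow\quad uv\text{ is $z$-resonant}.
\end{equation}

The \emph{spine tree} $T^{(n)}$ consists of a path $o=x_0,\dots,x_n$ and independent copies of $T$ rooted at $x_0,\dots,x_n$, which we call the \emph{attached trees}. Since the offspring distribution is Poisson, for $F\ge0$ we have
\begin{equation}\label{spine}
\E\sum_{|y|=n}F(T,o,y)=d^n\,\E F(T^{(n)},x_0,x_n).
\end{equation}
Reversing the spine yields the mass transport principle
\begin{equation}\label{mtp}
\E\sum_yF(T,o,y)=\E\sum_yF(T,y,o).
\end{equation}
We also recall that $\E|T_n|^2\le Cd^{2n}$, and that the ball of radius $n$ around a fixed vertex of $\GG$ can be coupled to coincide with $T_n$ outside an event of probability $Cd^{2n}/N$.

Finally, let $F_1,\dots,F_m$ be events adapted to a filtration, each with conditional probability at most $p\le1$ given the past. A union bound over subsets gives
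\begin{equation}\label{count}
\P(\text{at least $t$ of the events $F_j$ occur})\le2^mp^t .
\end{equation}

\section{Rarity of resonant paths}

For $R\ge n$ we consider the spine tree $T^{(n)}$ truncated at distance $R$ from $o$. Messages and resonances refer to this finite tree. A \emph{long segment} is an initial or terminal segment of the spine with at least $n/2$ vertices. We shall declare some vertices $y$ to be \emph{exceptional}, by a rule that depends on the untruncated tree and on $y$, but not on $z$ or $R$. Our goal is the following pair of estimates.
\begin{itemize}
\item[(i)] The expected number of exceptional vertices $y\in T$ with $|y|=n$ is at most $CD^{-c_0n}$.
\item[(ii)] Fix $R\ge n$ and a long segment, and condition on all trees attached outside the segment. Then the probability that $x_n$ is not exceptional and the segment is $z$-resonant is at most $CD^{-an}$.
\end{itemize}

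\begin{proposition}\label{prop:res}
\textup{(A)} For every $a>0$ there is a $D\in(1,2]$ such that \textup{(i)} and \textup{(ii)} hold for all $d\in(1,D]$ and all $z$ with $\im z>0$. Here no vertex is exceptional, and $c_0=1$.

\textup{(B)} Let $d>1$ and $D=d$. There is a $c_0\in(0,1]$, depending only on $d$, with the following property. For every $a>0$ there are a rule for exceptional vertices and a finite $E_1$ such that \textup{(i)} and \textup{(ii)} hold for all $z$ with $\im z>0$ and $|z|\ge E_1$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{Blocks at large energies}

A \emph{block} of length $\ell\ge2$ is a path $y_1,\dots,y_\ell$ with independent copies of $T$ attached to its vertices. Let $s_k$ be the number of its vertices at distance $k$ from $y_1$. Let $w_k$ be the number of closed walks of length $2k$ at $y_1$, and put $\mathbf w=(w_1,\dots,w_{\ell-1})$. For an event $\mathcal E$ we set
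\[
\pi(\mathcal E)=\max_{\mathbf n}\P(\mathbf w=\mathbf n,\ \mathcal E),\qquad\pi_\ell=\max_{\mathbf n}\P(\mathbf w=\mathbf n).
\]
Let $1\le k\le\ell-1$ and condition on the ball of radius $k-1$ around $y_1$. This ball determines $w_k-s_k$, and $s_k-1$ is Poisson with mean $ds_{k-1}\ge1$. Therefore
\begin{equation}\label{atom}
\text{every value of $w_k$ has conditional probability at most }\min\{e^{-1},s_{k-1}^{-1/2}\}.
\end{equation}

Now truncate the attached trees at arbitrary deterministic heights, each at least $\ell$, and let $H'$ be the resulting adjacency matrix. Write $\Pi_y$ for the projection onto $\delta_y$. If a message $\zeta$ with $\im\zeta\ge0$ enters the block at $y_1$, then the message leaving it at $y_\ell$ is
\[
g=(H'-\zeta\Pi_{y_1}-z)^{-1}_{y_\ell y_\ell}.
\]

\begin{lemma}\label{lem:block}
Let $\delta>0$ and suppose that $d^\ell\pi_\ell\le1/4$. There is an $E_1$, depending only on $\ell$, $\delta$ and an upper bound on $d$, such that for $|z|\ge E_1$, all heights, all deterministic $\zeta$ and all events $\mathcal E$,
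\[
\P(g\text{ is large},\ \mathcal E)\le\delta+\one(\zeta\text{ is large})\,\pi(\mathcal E).
\]
\end{lemma}

\begin{proof}
Let $\Lambda\ge1$ bound both $\E|T_{2\ell}|$ and the expected size of the ball of radius $\ell$ around $y_1$. Choose $M$ with $3\Lambda^2/M\le\min\{\delta,d^{-\ell}/4\}$, and set $E_1=(4M)^{2\ell}$. Call the block \emph{typical} if this ball has at most $M$ vertices and no vertex at distance $\ell$ from $y_1$ sends a large message towards $y_1$.

Suppose that the block is typical and $g$ is large. Let $B$ be the ball of radius $\ell-1$ around $y_1$, with adjacency matrix $H_B$. Eliminating the vertices outside $B$ gives $g=(H_B-\Delta_0-\zeta\Pi_{y_1}-z)^{-1}_{y_\ell y_\ell}$, where $\Delta_0$ is diagonal and $\|\Delta_0\|\le M/2$. Put $\Delta=\Delta_0+g^{-1}\Pi_{y_\ell}$. Then $\Delta$ is supported at distance $\ell-1$ from $y_1$, we have $\|H_B-\Delta\|\le4M$, and $H_B-\Delta-\zeta\Pi_{y_1}-z$ is singular. It follows that $\zeta\ne0$ and
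\begin{equation}\label{digits}
\frac1\zeta=(H_B-\Delta-z)^{-1}_{y_1y_1}=-\sum_{j\ge0}\frac{m_j}{z^{j+1}},\qquad m_j=\bigl((H_B-\Delta)^j\bigr)_{y_1y_1}.
\end{equation}
In particular $\zeta$ is large. We have $|m_j|\le(4M)^j$, and for $j\le2\ell-2$ the number $m_j$ counts closed walks and is an integer. Two series of this form that first differ at an index $j\le2\ell-2$ have different sums, because $2\sum_{i\ge1}(4M)^{j+i}|z|^{-i}<1$. Hence $z$ and $\zeta$ determine $\mathbf w$. We have shown that
\begin{equation}\label{blockstep}
\P(g\text{ is large},\ \mathcal E)\le\P(\text{the block is not typical})+\one(\zeta\text{ is large})\,\pi(\mathcal E).
\end{equation}

Let $u_h$ be the probability that the $(o,o)$ entry of the Green function of $T_h$ is large. If $u_h\le2\Lambda/M$ for all $h<R$, then for blocks with heights at most $R$,
\begin{equation}\label{atyp}
\P(\text{the block is not typical})\le\Lambda/M+\Lambda\cdot2\Lambda/M\le3\Lambda^2/M .
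\end{equation}
It therefore suffices to prove $u_R\le2\Lambda/M$ by induction on $R$. For $R<2\ell$ we have $u_R\le\P(|T_{2\ell}|>M)\le\Lambda/M$. Let $R\ge2\ell$. If $|T_\ell|\le M$ and the Green function at $o$ is large, then some vertex $y$ with $|y|=\ell$ sends a large message to its parent. We apply \eqref{spine} to $y$, and then \eqref{blockstep} and \eqref{atyp} to the block formed by the ancestors of $y$. This gives
\[
u_R\le\Lambda/M+d^\ell u_{R-\ell}\bigl(3\Lambda^2/M+\pi_\ell\bigr)\le\Lambda/M+u_{R-\ell}/2\le2\Lambda/M .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:res} (A)}

It suffices to bound the probability in (ii) by $Cp^n$ for all $d\in(1,2]$, with an absolute constant $p<1$. We call $g_{x_k\to x_{k+1}}$ a \emph{forward} message and $g_{x_{k+1}\to x_k}$ a \emph{backward} message. The first depends only on the trees attached to $x_0,\dots,x_k$, and the second only on the remaining trees.

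Take $\ell=8$ and $\delta=e^{-7}$. By \eqref{atom} we have $\pi_8\le e^{-7}$, so that $d^8\pi_8\le1/4$. Let $E_1$ be the absolute constant given by Lemma \ref{lem:block}.

Suppose first that $|z|\ge E_1$. Omit the vertices at depth greater than $R-8$ and divide the segment into consecutive blocks of length $8$. There are $m\ge n/16-3$ edges between consecutive blocks. If all of them are resonant, then at least $m/2$ of them have a large forward message, or at least $m/2$ have a large backward message. Expose the blocks in the forward order. By Lemma \ref{lem:block}, each of the $m$ forward messages is large with conditional probability at most $2e^{-7}\le1/16$. The same holds for the backward messages in the reverse order. By \eqref{count}, the segment is resonant with probability at most $2\cdot2^m16^{-m/2}=2^{1-m}$.

Now suppose that $|z|\le E_1$. Let $\xi_k$ be the number of childless children of $x_k$ in its untruncated attached tree. It is Poisson with mean $de^{-d}$ and independent of the rest of that tree. If $k<R$, these children contribute $-\xi_k/z$ to the denominator in \eqref{schur}. Let $h=\lceil4E_1\rceil$. There is an absolute constant $\vartheta>0$ such that the law of $\xi_k$ dominates $\vartheta$ times the uniform law on $\{0,h,\dots,15h\}$. We may therefore declare each $x_k$ \emph{active} independently with probability $\vartheta$, in such a way that $\xi_k$ has this uniform law when $x_k$ is active.

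Fix at least $n/4-1$ disjoint edges of the segment that avoid depth $R$. Let $m$ be the number of those with two active endpoints. Condition on everything except the values of $\xi_k$ at active vertices of the segment. The sixteen possible values of $\xi_k/z$ are at mutual distance at least $4$. So, whatever message enters an active vertex, at most one of these values makes the outgoing message large. As before, all $m$ edges are resonant with conditional probability at most $2^{1-m}$. Finally, $\E2^{-m}\le(1-\vartheta^2/2)^{n/4-1}$. \qed

\subsection{Proof of Proposition \ref{prop:res} (B)}

The bound \eqref{atom} is strong only if the attached trees are large. We show that paths along which they are small for half of the way are absent from $T$.

Let $q$ be the extinction probability of $T$. From $q=e^{-d(1-q)}$ and $\log(1/q)<q^{-1/2}-q^{1/2}$ we get
\[
d\sqrt q<1 .
\]
Hence we may fix $q_1\in(q,1)$, $\alpha\in(0,1/2)$ and $\varepsilon>0$, depending only on $d$, such that $\tau=q_1^{1-3\varepsilon}$ satisfies $d\tau^\alpha<1$. Choose $c_0\in(0,1]$ with $d\tau^\alpha<d^{-c_0}$.

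Given $a$, we choose a large $K$, then $k_0$, and then a large $\ell$. The generation sizes of $T$ tend to infinity on survival. We may therefore choose $k_0$ so that, with probability at least $1-q_1$, every generation from the $k_0$-th on has at least $K$ vertices. Call a block \emph{thick} if the tree attached to some $y_i$ with $\varepsilon\ell<i\le(1-\varepsilon)\ell$ has this property, and \emph{thin} otherwise. For large $\ell$, a block is thin with probability at most $\tau^\ell$.

In a thick block, read in either direction, $s_k\ge K$ for all $k\ge(1-\varepsilon)\ell+k_0$. Thus \eqref{atom} gives, for large $\ell$,
\[
\pi(\text{thick})\le\delta:=K^{-\varepsilon\ell/4},\qquad\pi_\ell\le\tau^\ell+\delta .
\]
Since $d\tau<1$, we have $d^\ell\pi_\ell\le1/4$ for large $K$ and $\ell$. Let $E_1$ be given by Lemma \ref{lem:block}.

Divide the path from $o$ to a vertex $y$ with $|y|=n$ into $\lfloor n/\ell\rfloor$ consecutive blocks, starting at $o$. Call $y$ exceptional if at least $\alpha n/\ell$ of these blocks are thin. By \eqref{spine} and \eqref{count}, the expected number of such $y$ is at most $(2^{1/\ell}d\tau^\alpha)^n$. This proves (i) for large $\ell$.

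To prove (ii), consider the blocks that lie in the segment and at depth at most $R-\ell$. There are at least $n/(2\ell)-4$ of them. If $x_n$ is not exceptional, at least $t+1$ of them are thick, where $t=(1/2-\alpha)n/\ell-5$. Let $F_j$ be the following event: the forward message leaving block $j$ is large, and either block $j$ is thick or the forward message entering it is not large. Define $F_j'$ in the same way with backward messages. By Lemma \ref{lem:block}, $F_j$ has conditional probability at most $2\delta$ given everything before block $j$. The same bound holds for $F_j'$ given everything after block $j$.

Suppose that the segment is resonant, and let $i<i'$ be successive thick blocks. Consider the edge between blocks $i$ and $i+1$. If its forward message is large then $F_i$ occurs. Otherwise its backward message is large. In that case let $j$ be the largest index in $(i,i']$ for which the backward message leaving block $j$ is large; then $F_j'$ occurs. Different pairs $(i,i')$ produce different events, so at least $t/2$ events of one of the two families occur. By \eqref{count}, the probability in (ii) is at most
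\[
2\cdot2^{n/\ell}(2\delta)^{t/2}\le C\,4^{n}K^{-\varepsilon(1/2-\alpha)n/8}.
\]
This is at most $Cd^{-an}$ if $K$ was chosen large enough. \qed

\section{Localization: proof of Theorem \ref{thm:loc}}

We treat the cases (A) and (B) of Proposition \ref{prop:res} together. Since $c_0$ does not depend on $a$, we may fix
\begin{equation}\label{constants}
\gamma=\lceil4/c_0\rceil,\qquad\beta=1000\gamma^2,\qquad b=20\beta,\qquad a=30b,\qquad\theta=D^{-b}.
\end{equation}
In case (A) we set $d_0=D$ and $\cJ=\cI=\R$. For $d>d_0$ we use case (B), and set
\[
E_*=\max\{E_1+1,\theta^{-1}\},\qquad\cJ=\{E:|E|>E_*\},\qquad E_0(d)=4E_* .
\]
In both cases $d\le D$ and $\cI\subset\cJ$. Let $\cT_n$ be the event that $T$ has no exceptional vertex at depth $n$ or more. These events increase with $n$, and $\P(\cT_n^c)\le CD^{-c_0n}$.

Let $H_R$ be the adjacency matrix of $T_R$, with eigenprojections $P_\lambda$. For each $\lambda\in\cJ$ with $P_\lambda\delta_o\ne0$, put $\psi_\lambda=P_\lambda\delta_o/\|P_\lambda\delta_o\|$. These vectors are real and orthonormal, and the correlator of $H_R$ on $\cJ$ is
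\[
Q_R(o,y)=\sum_\lambda|\psi_\lambda(o)\psi_\lambda(y)| .
\]

\begin{proposition}\label{prop:two}
Let $\mathcal A_n$ be the event that $|\psi_\lambda(o)|\ge\theta^n$ and $|\psi_\lambda(y)|\ge\theta^n$ for some $\lambda\in\cJ$ and some $y$ with $|y|=n$. Then $\P(\mathcal A_n\cap\cT_n)\le C\theta^n$ for all $R\ge n\ge1$.
\end{proposition}

We first deduce the theorem from this estimate.

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Let $n_\lambda$ be the largest $n\ge1$ such that $\max_{|y|=n}|\psi_\lambda(y)|\ge\theta^n$, and let $n_\lambda=0$ if there is none. The event $\mathcal B_n=\{\sum_{|y|>n}\theta^{2|y|}>1/2\}$ has probability at most $C\theta^n$. Outside $\mathcal B_n$, each $\psi_\lambda$ with $n_\lambda\le n$ has at least half of its mass in $T_n$. By Bessel's inequality there are then at most $2|T_n|$ such vectors. Hence
\[
\sum_{\lambda:\,n_\lambda=n}\psi_\lambda(o)^2\le\one_{\mathcal A_n}+\one_{\mathcal B_n}+2|T_n|\theta^{2n}.
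\]
For $|y|=n$, we split the sum defining $Q_R(o,y)$ according to whether $n_\lambda\ge n$. The Cauchy-Schwarz inequality gives
\[
Q_R(o,y)^2\le2\sum_{\lambda:\,n_\lambda\ge n}\psi_\lambda(o)^2+2\cdot\one_{\mathcal B_n}+4|T_n|\theta^{2n}.
\]
Since $\cT_n\subset\cT_k$ for $k\ge n$, Proposition \ref{prop:two} yields, uniformly in $R$,
\begin{equation}\label{corr}
\E\Bigl[\one_{\cT_n}\max_{|y|=n}Q_R(o,y)^2\Bigr]\le C\theta^n .
\end{equation}

As $R\to\infty$, the operators $H_R$ converge to $H$ on a core, and hence in the strong resolvent sense. The correlator is the total variation on the open set $\cJ$ of a spectral measure, so $Q_\cJ(o,y)\le\liminf_RQ_R(o,y)$. By Fatou's lemma, \eqref{corr} also holds for $Q_\cJ$. Therefore
\[
\sum_nd^n\,\E\Bigl[\one_{\cT_n}\sum_{|y|=n}Q_\cJ(o,y)\Bigr]\le C\sum_nD^{2n}\theta^{n/2}<\infty .
\]
Almost surely $\cT_n$ holds for all large $n$. This proves \eqref{dynloc} for $x=o$, and \eqref{mtp} extends it to all $x$.

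By \eqref{dynloc}, the orbit $\{e^{\ii tH}\one_\cI(H)\delta_x:t\in\R\}$ is precompact. By the RAGE theorem, $\mu_x$ is pure point in $\cI$. The vectors $\one_{\{\lambda\}}(H)\delta_x$ with $\lambda\in\cI$ thus span the range of $\one_\cI(H)$, and their entries are bounded by $Q_\cI(x,\cdot)$.
\end{proof}

\subsection{Two deterministic lemmas}

Let $\psi=\psi_\lambda$ and let $y\ne o$ be a vertex of $T_R$. We call $\psi(u)^2+\psi(v)^2$ the \emph{weight} of the edge $uv$. Let $uv$ be an edge of minimal weight $w$ on the path from $o$ to $y$, with $u$ the parent of $v$. Removing it splits $T_R$ into two trees $T^-\ni o,u$ and $T^+\ni v,y$. We write $H_U$ for the adjacency matrix of a vertex set $U$. For $z=E+\ii\eta$ define
\[
\sigma^-(z)=\eta\im(H_{T^-}-\ii\Pi_u-z)^{-1}_{oo},\qquad\sigma^+(z)=\eta\im(H_{T^+}-\ii\Pi_v-z)^{-1}_{yy}.
\]
The first lemma shows that each of the two trees locates $\lambda$ on the scale $w$.

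\begin{lemma}\label{lem:list}
We have $\sigma^\pm\ge0$ and $\sum_{E\in\eta\mathbb Z}\sigma^\pm(E+\ii\eta)\le5$ for every $\eta>0$. If $|E-\lambda|\le\eta$ and $w\le16\eta$, then $\psi(o)^2\le18\sigma^-(z)$ and $\psi(y)^2\le18\sigma^+(z)$.
\end{lemma}

\begin{proof}
The two cases are identical, so consider $\sigma^-$. The matrix $\widetilde G=(H_{T^-}-\ii\Pi_u-z)^{-1}$ is symmetric and satisfies
\[
\im\widetilde G_{oo}=\eta\|\widetilde G\delta_o\|^2+|\widetilde G_{ou}|^2 .
\]
Since $\widetilde G_{oo}\sim-1/z$ at infinity, $\widetilde G_{oo}$ is the Stieltjes transform of a probability measure. The first claim follows from $\sum_{E\in\eta\mathbb Z}\eta^2/((x-E)^2+\eta^2)\le1+\pi$.

The restriction $\phi$ of $\psi$ to $T^-$ satisfies
\[
(H_{T^-}-\ii\Pi_u-z)\phi=(\lambda-z)\phi-(\psi(v)+\ii\psi(u))\delta_u .
\]
Hence $|\psi(o)|\le\sqrt2\,\eta\|\widetilde G\delta_o\|+\sqrt w\,|\widetilde G_{ou}|$. By the Cauchy-Schwarz inequality, $\psi(o)^2\le(2\eta+w)\im\widetilde G_{oo}$.
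\end{proof}

The second lemma is a quantitative unique continuation principle. Let $U$ be the set of vertices of $T^+$ that are joined to $v$ by a path of edges of weight at least $w$. Note that $v,y\in U$.

\begin{lemma}\label{lem:uc}
Let $k=\max_{x\in U}|x|$ and $M=|T_{k+1}|$. Then $|\psi(y)|\le2^{2M^3}\sqrt w$.
\end{lemma}

\begin{proof}
Let $\partial U$ be the set of vertices of $U$ with a neighbour in $T_R\setminus U$, and let $\phi$ be the restriction of $\psi$ to $U$. At most $M$ edges leave $U$, and each has weight at most $w$. Thus
\[
|\phi(x)|\le\sqrt w\quad(x\in\partial U),\qquad\|(H_U-\lambda)\phi\|\le M\sqrt w .
\]
We may assume that $\|\phi\|>\sqrt w$. Since $\|H_U\|\le M$, this implies $|\lambda|\le2M$. Then $\|(H_U^i-\lambda^i)\phi\|\le i(2M)^i\sqrt w$, and therefore
\begin{equation}\label{krylov}
|\langle H_U^i\delta_x,\phi\rangle|\le(2M)^M\sqrt w\qquad(x\in\partial U,\ 0\le i<M).
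\end{equation}

Let $\mathcal K$ be the span of the vectors $H_U^i\delta_x$ in \eqref{krylov}. Its orthogonal complement in $\ell^2(U)$ is invariant under $H_U$ and consists of vectors that vanish on $\partial U$. Extended by zero, it is therefore invariant under $H_R$. It is orthogonal to $\delta_o$, and hence to $P_\lambda\delta_o$. It follows that $\phi\in\mathcal K$.

Choose a basis of $\mathcal K$ among the vectors $H_U^i\delta_x$, and let $V$ be the matrix with these columns. It has integer entries, so $\det V^{\mathsf T}V\ge1$. It has at most $M$ columns and $\|V\|\le M^M$. So its least singular value is at least $M^{-M(M-1)}$. By \eqref{krylov},
\[
\|\phi\|\le M^{M(M-1)}\|V^{\mathsf T}\phi\|\le M^{M(M-1)}\sqrt M\,(2M)^M\sqrt w\le2^{2M^3}\sqrt w .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:two}}

By Markov's inequality, outside an event of probability $C\theta^n$ we have $|T_k|\le D^{2bk}$ for all $k\ge n$. Suppose that this holds together with $\mathcal A_n\cap\cT_n$. Let $\psi$ and $y$ be as in the definition of $\mathcal A_n$, and let $uv$, $w$, $U$ and $k\ge n$ be as above.

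By Lemma \ref{lem:uc} we have $0<w\le1$. Choose $j\in\mathbb N$ such that $\eta=2^{-j}\in(w/16,w/8]$. Choose $E\in\eta\mathbb Z$ with $|E-\lambda|\le\eta$, and set $z=E+\ii\eta$. Since $\dist(E,\cJ)\le1$, Proposition \ref{prop:res} applies at $z$. We record three facts.
\begin{itemize}
\item[(a)] Every edge of weight at least $w$ is $z$-resonant. This follows from \eqref{rescrit} and $\im G_{xx}(z)\ge\psi(x)^2/(2\eta)$.
\item[(b)] We have $18\theta^{-2n}\sigma^\pm(z)\ge1$ for both signs, by Lemma \ref{lem:list}.
\item[(c)] We have $j\le10D^{12bk}$. Indeed, Lemma \ref{lem:uc} gives $D^{-bn}\le2^{2M^3+2-j/2}$ with $M\le D^{4bk}$.
\end{itemize}

Suppose first that $k\le2n$. The edge $uv$ splits the path from $o$ to $y$ into two segments. One of them is long, and it is resonant by (a). We take a union bound over $y$, the position of $uv$, the scale $j\le10D^{24bn}$, and the points $E\in2^{-j}\mathbb Z$ with $\dist(E,\cJ)\le1$. By (b), we may insert in each term the factor $18\theta^{-2n}\sigma^\pm(z)$, computed from the side that does not contain the long segment. After we apply \eqref{spine}, this factor depends only on trees attached outside the long segment. We condition on these trees and use (ii), recalling that $y$ is not exceptional. The sum over $E$ is then bounded by Lemma \ref{lem:list}. The total contribution of this case is at most
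\[
C\,d^n\,n\,D^{24bn}\,\theta^{-2n}D^{-an}\le C\theta^n .
\]

Suppose next that $k>2n$. Pick $y'\in U$ with $|y'|=k$. It is not exceptional. The path from $v$ to $y'$ is resonant by (a), and it is a long segment of the path from $o$ to $y'$. We repeat the union bound with $y'$ in place of $y$, with $j\le10D^{12bk}$, and with the factor $18\theta^{-2n}\sigma^-(z)$. The contribution is at most
\[
C\sum_{k>2n}d^k\,n\,D^{12bk}\,\theta^{-2n}D^{-ak}\le C\theta^n .
\]
This proves the proposition. \qed

\section{Poisson statistics: proof of Theorems \ref{thm:poisson} and \ref{thm:vec}}

In this section we prove \eqref{poisson} and Theorem \ref{thm:vec}. The positivity of $\varrho$ is proved in Section \ref{sec:pos}. Fix a compact interval $I\subset\cI$, and a compact interval $I'\subset\cI$ that contains $I$ in its interior.

\subsection{Regular vertices}

\begin{definition}
Let $v$ be a vertex of $T$ or $\GG$, let $B$ be the ball of radius $m$ around $v$, and let $H_B$ be the adjacency matrix of $B$. We call $v$ \emph{$m$-regular} if
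\[
\sum_{x\in B,\ x'\notin B,\ x\sim x'}\bigl|(H_B-z)^{-1}_{vx}\bigr|\le\frac{D^{-\beta m}}{|\im z|}\qquad\text{whenever }\re z\in\cI,\ 0<|\im z|\le1 .
\]
\end{definition}

This property depends only on the ball of radius $m+1$ around $v$. Let $\cR_m$ be the event that, in $T$, the root is $m$-regular and every vertex of $T_m$ is $\gamma m$-regular.

\begin{lemma}\label{lem:reg}
We have $\P(\cR_m^c)\le CD^{-c_0m}$.
\end{lemma}

\begin{proof}
Let $G$ be the Green function of $T_m$, and put $Q^*=\max_{|y|=m}Q_m(o,y)\le1$. We claim that for $|y|=m$ and $z$ as in the definition,
\begin{equation}\label{Gdecay}
|G_{oy}(z)|\le2(\theta^m+Q^*)^{1/5}/|\im z| .
\end{equation}
The eigenvalues in $\cJ$ contribute at most $Q^*/|\im z|$, which settles case (A). In case (B), let $F(z)$ be the contribution of the remaining eigenvalues. It is analytic and bounded by one on $\{|z|\ge2E_*\}$. On the part of the circle $|z|=2E_*$ where $|\im z|\ge E_*$, we have $|F|\le\theta^m+Q^*$ by \eqref{product}. This part makes up two thirds of the circle, so its harmonic measure from any point with $|z|\ge4E_*$ is at least $2/9$. Now \eqref{Gdecay} follows from the subharmonicity of $\log|F|$.

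By \eqref{corr}, we have $\E[\one_{\cT_m}|T_{m+1}|(\theta^m+Q^*)^{1/5}]\le CD^m\theta^{m/10}=CD^{m-2\beta m}$. By Markov's inequality, the root fails to be $m$-regular with probability at most $CD^{-c_0m}$. By \eqref{mtp}, the expected number of vertices of $T_m$ that are not $\gamma m$-regular is
\[
\E\bigl[|T_m|\,\one(o\text{ is not $\gamma m$-regular})\bigr]\le CD^{m-c_0\gamma m/2}\le CD^{-m}.\qedhere
\]
\end{proof}

We write $H^{(W)}$ and $A^{(W)}$ for the operators obtained by deleting a finite vertex set $W$. The next lemma is stated for $H$, and it holds with the same proof for $A$.

\begin{lemma}\label{lem:local}
Let $\varphi$ be smooth and supported in $I'$. If $v$ is $m$-regular and $B$ is its ball of radius $m$, then
\begin{equation}\label{local}
\|\varphi(H)\delta_v-\varphi(H_B)\delta_v\|\le CD^{-\beta m}\|\varphi\|_{C^4}.
\end{equation}
If all vertices of $W$ are $m$-regular, $k$ edges leave $W$, and $\dist(x,W)>m$, then
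\begin{equation}\label{delete}
|\varphi(H)_{xx}-\varphi(H^{(W)})_{xx}|\le CkD^{-\beta m}\|\varphi\|_{C^4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $G$, $G_B$ and $G^{(W)}$ be the three resolvents. The resolvent identity gives $\|G\delta_v-G_B\delta_v\|\le D^{-\beta m}|\im z|^{-2}$. In the second situation it follows that $|G_{xu}|\le D^{-\beta m}|\im z|^{-2}$ for $u\in W$. Hence
\[
|G_{xx}-G^{(W)}_{xx}|=\Bigl|\sum_{u\in W,\ u'\notin W,\ u\sim u'}G_{xu}G^{(W)}_{u'x}\Bigr|\le kD^{-\beta m}|\im z|^{-3}.
\]
Now apply the Helffer-Sj\"ostrand formula, using an extension $\tilde\varphi$ supported in $I'+\ii[-1,1]$ with $|\bar\partial\tilde\varphi|\le C\|\varphi\|_{C^4}|\im z|^3$.
\end{proof}

\subsection{A neighbourhood contributes only one eigenvalue}

Fix a smooth $f\ge0$ supported in $[-L,L]$, and write $f_E(x)=f(N(x-E))$. Set
\[
r=\Bigl\lfloor\frac{\log N}{100\gamma^2\log D}\Bigr\rfloor,\qquad r'=(\gamma+1)r,\qquad\text{so that}\qquad D^{\gamma^2r}\le N^{1/100},\quad D^{-\beta r}\le CN^{-10}.
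\]
For a large constant $K$, let
\[
\cG=\{E\in I:\mu([E-\eta,E+\eta])\le K\eta\text{ for all }\eta>0\}.
\]
By the Hardy-Littlewood maximal inequality, $I\setminus\cG$ has Lebesgue measure at most $C/K$. So it suffices to prove \eqref{poisson} with $\cG$ in place of $I$. From now on constants may depend on $K$ and $f$. Define the measure
\[
\MM_N(\mathrm d\omega,\mathrm d\lambda,\mathrm dE)=\one_\cG(E)\,Nf_E(\lambda)\,\P(\mathrm d\omega)\,\mu_o(\mathrm d\lambda)\dd E .
\]
In the variables $\omega$, $\lambda$ and $t=N(\lambda-E)$, it is dominated by the finite measure $\P(\mathrm d\omega)\mu_o(\mathrm d\lambda)f(t)\dd t$. Its marginal in $E$ has density at most $C$. The following lemma takes the place of Minami's estimate.

\begin{lemma}\label{lem:one}
As $N\to\infty$, the difference $\sum_{x\in T_{r'}}f_E(H)_{xx}-f_E(\lambda)$ tends to zero in $\MM_N$-measure.
\end{lemma}

\begin{proof}
We first show that almost surely every multiple eigenvalue of $H$ is an atom of $\mu$. A multiple eigenvalue $\lambda$ has an eigenfunction that vanishes at $o$. Let $v$ be a vertex of minimal depth in its support. The eigenvalue equation at the parent of $v$ shows that a sibling $v'$ of $v$ is also in the support. Restricting the eigenfunction to the descendant trees of $v$ and $v'$, we see that $\lambda$ is an atom of the root spectral measures of both. These trees are independent copies of $T$. The first measure has countably many atoms, and a given number that is not an atom of $\mu$ is almost surely not an atom of the second. This proves the claim.

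An atom of $\mu$ within distance $L/N$ of a point of $\cG$ has mass at most $KL/N$. So the $\MM_N$-measure of the set where $\lambda$ is an atom of $\mu$ tends to zero. By Theorem \ref{thm:loc}, we may therefore assume that $\lambda$ is a simple eigenvalue of $H$, with normalized eigenfunction $\psi$. For fixed $T$, $\lambda$, $t$ and $m_0$, dominated convergence gives
\[
\lim_{N\to\infty}\sum_{|x|\le(\gamma+1)m_0}f_E(H)_{xx}=f(t)\sum_{|x|\le(\gamma+1)m_0}|\psi(x)|^2 .
\]
The right-hand side tends to $f(t)=f_E(\lambda)$ as $m_0\to\infty$.

It remains to control the shells $\mathcal S_m=\{x:(\gamma+1)m<|x|\le(\gamma+1)(m+1)\}\subset T_{4\gamma m}$, for $m_0\le m<r$. Let $\cR_m'=\cR_m\cap\{|T_{m+1}|\le D^{2m}\}$. By Lemma \ref{lem:reg}, the probabilities of the complements of these events are summable. It is therefore enough to prove, for large $m$ and $N$, that
\begin{equation}\label{shell}
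\int\one_{\cR_m'}\sum_{x\in\mathcal S_m}f_E(H)_{xx}\dd\MM_N\le CD^{-m}+CD^{6\gamma m}/N .
\end{equation}

Let $\eta=D^{-\beta m/10}+L/N$. Put $W=T_m$, and let $\nu$ be the sum over $x\in\mathcal S_m$ of the spectral measures of $H^{(W)}$ at $x$. Apply \eqref{delete} to a smooth bump that equals one on $[E-\eta,E+\eta]$. On $\cR_m$ this gives
\[
\sum_{x\in\mathcal S_m}f_E(H)_{xx}\le C\nu([E-2\eta,E+2\eta])+C|T_{4\gamma m}|^2D^{-\beta m/2}.
\]
The last term contributes at most $CD^{-m}$ to \eqref{shell}.

For the first term, let $\cG'$ be the set of points within $2\eta$ of a point of $\cG$. For $\zeta\in\cG'$, let $0\le\varphi_\zeta\le1$ be a bump that equals one within distance $3\eta$ of $\zeta$, vanishes beyond distance $4\eta$, and has $\|\varphi_\zeta\|_{C^4}\le C\eta^{-4}$. Under $\MM_N$ we have $E\in\cG$ and $|E-\lambda|\le\eta$. So the first term contributes at most
\[
C\,\E\Bigl[\one_{\mathcal E}\int_{\cG'}\varphi_\zeta(H)_{oo}\,\nu(\mathrm d\zeta)\Bigr],\qquad\mathcal E=\{o\text{ is $m$-regular},\ |T_{m+1}|\le D^{2m}\}.
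\]
On $\mathcal E$, \eqref{local} allows us to replace $\varphi_\zeta(H)_{oo}$ by $\varphi_\zeta(H_m)_{oo}$ with an error $CD^{-\beta m/2}$. The event $\mathcal E$ and the matrix $H_m$ are determined by $T_{m+1}$. Given $T_{m+1}$, the forest $T\setminus W$ consists of independent copies of $T$. Hence on $\mathcal E$ we have $\E[\nu\,|\,T_{m+1}]\le D^{2m}\bar\nu$, for a deterministic measure $\bar\nu$ of mass at most $CD^{4\gamma m}$. We condition on $T_{m+1}$ and then use \eqref{local} again to return to $H$. This gives the bound
\[
CD^{2m}\int_{\cG'}\Bigl(\int\varphi_\zeta\dd\mu+D^{-\beta m/2}\Bigr)\bar\nu(\mathrm d\zeta)\le CD^{6\gamma m}\eta ,
\]
where we used $\int\varphi_\zeta\dd\mu\le6K\eta$. This proves \eqref{shell}.
\end{proof}

\subsection{Proof of \eqref{poisson}}

Write $X=\tr f_E(A)$ and $X^{(W)}=\tr f_E(A^{(W)})$. For $s\in[0,1]$ let
\[
\Phi_k(E,s)=\E\exp\bigl(-sX^{(\{1,\dots,k\})}\bigr),\qquad\Phi_0(E,s)=\E e^{-sX}.
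\]
We derive an approximate differential equation for $\Phi_0$ in the variable $s$.

If all vertices of $W\subset\GG$ are $\gamma r$-regular, then \eqref{delete} and $\|f_E\|_{C^4}\le CN^4$ give
\begin{equation}\label{split}
X-X^{(W)}=\sum_{\dist(x,W)\le\gamma r}f_E(A)_{xx}-\sum_{1\le\dist(x,W)\le\gamma r}f_E(A^{(W)})_{xx}+O(N^{-3}).
\end{equation}
Each summand is nonnegative, and its integral over $E\in\R$ is $\|f\|_1/N$. The vertices $1,\dots,\lfloor D^{2r}\rfloor$ are all $\gamma r$-regular outside an event of probability $CD^{2r}(D^{-c_0\gamma r}+N^{-9/10})=o(1)$. Their $\gamma r$-neighbourhood has expected size at most $CD^{(2+\gamma)r}$. Summing \eqref{split} over the sets $W=\{1,\dots,k\}$, we obtain
\begin{equation}\label{stable}
\int_I\max_{k\le D^{2r}}|\Phi_k-\Phi_0|\dd E\le o(1)+CD^{(4+\gamma)r}/N=o(1).
\end{equation}

From now on $W$ is the ball of radius $r$ around the vertex $1$ of $\GG$, and $A_W$ is its adjacency matrix. Couple $\GG$ and $T$ so that, with probability $1-o(1)$, the ball of radius $4\gamma^2r$ around $1$ coincides with $T_{4\gamma^2r}$. Let $\Omega$ be the intersection of this event with $\cR_r\cap\cR_{r'}$. Then $\P(\Omega)=1-o(1)$.

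Fix $s$, and put $h=fe^{-sf}$ and $h_E(x)=h(N(x-E))$. We write $\simeq$ for equality up to $o(1)$ in $L^1(\P\otimes\one_\cG\dd E)$. We claim that
\begin{equation}\label{three}
Nh_E(A)_{11}\simeq Nh_E(A_W)_{11}\simeq Nh_E(H)_{oo}.
\end{equation}
Indeed, on $\Omega$ the differences are $O(N^{-5})$ by \eqref{local}. The complement of $\Omega$ is negligible, because each of the three functions always has $E$-integral at most $\|f\|_1$. The case $s=0$ gives \eqref{three} for $f$.

On $\Omega$ we may apply \eqref{split}. By \eqref{local}, its first sum equals $\sum_{x\in T_{r'}}f_E(H)_{xx}+o(1)$. Call its second sum $Y$. We show that $Y\to0$ in $\MM_N$-measure.

Let $\mathcal F$ be generated by $W$ and by the entries of $A$ with an index in $W$. Given $\mathcal F$, the graph $\GG\setminus W$ has law $G(N-|W|,d/N)$. Let $\Omega'\in\mathcal F$ be the event that the ball of radius $r+1$ around $1$ has at most $D^{2r}$ vertices; it has probability $1-o(1)$. Every vertex contributing to $Y$ lies within distance $\gamma r$, in $\GG\setminus W$, of a neighbour of $W$. Hence on $\Omega'$ we have
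\[
\E[Y\,|\,\mathcal F]\le\epsilon(E):=D^{2r}\sum_{k\le D^{2r}}\epsilon_k(E).
\]
Here $\epsilon_k(E)$ is the expected sum of the diagonal entries of $f_E$ over the ball of radius $\gamma r$ around a fixed vertex of $G(N-k,d/N)$. Since $\int\epsilon_k\dd E\le CD^{\gamma r}/N$, we have $\int\epsilon\dd E=o(1)$. Using \eqref{three} twice, we find
\[
\int\min\{Y,1\}\dd\MM_N\le\int_\cG\E\bigl[Nf_E(A_W)_{11}\bigr]\min\{\epsilon(E),1\}\dd E+o(1)\le C\int\epsilon\dd E+o(1)=o(1).
\]
Together with Lemma \ref{lem:one}, this shows that
\begin{equation}\label{palm}
X-X^{(W)}-f_E(\lambda)\longrightarrow0\qquad\text{in $\MM_N$-measure}.
\end{equation}

We now use, in turn, the exchangeability of the vertices, \eqref{three}, \eqref{palm}, conditioning on $\mathcal F$, and \eqref{stable}:
\begin{align*}
-\partial_s\Phi_0=\E\bigl[Nf_E(A)_{11}e^{-sX}\bigr]
&\simeq\E\bigl[Nf_E(H)_{oo}e^{-sX}\bigr]\simeq\E\bigl[Nh_E(H)_{oo}e^{-sX^{(W)}}\bigr]\\
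&\simeq\E\bigl[\one_{\Omega'}Nh_E(A_W)_{11}\Phi_{|W|}\bigr]\simeq\Phi_0\,N\!\int h_E\dd\mu .
\end{align*}
On $\cG$ the functions $N\int h_E\dd\mu$ are uniformly bounded. By Lebesgue's differentiation theorem they converge almost everywhere to $\varrho(E)\int h\dd t$. Thus, for each $s$,
\[
\int_\cG\Bigl|\partial_s\Phi_0+\Phi_0\,\varrho(E)\int fe^{-sf}\dd t\Bigr|\dd E\longrightarrow0 ,
\]
and the left-hand side is bounded uniformly in $s$ and $N$. We multiply by the integrating factor $\exp(\varrho(E)\int(1-e^{-sf})\dd t)$, which is essentially bounded on $\cG$, and integrate over $s\in[0,1]$. This proves \eqref{poisson} on $\cG$. Letting $K\to\infty$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:vec}}

For $f$ as above, let $Z_f=\sum_{\dist(x,y)>m}f_E(A)_{xy}^2$. On $\Omega$, both $f_E(A)\delta_1$ and $f_E(H)\delta_o$ are within $O(N^{-6})$ of $f_E(A_W)\delta_1$. Also, $\int N\|f_E(A)\delta_1\|^2\dd E=\|f\|_2^2$ for every graph. Exchangeability and Minkowski's inequality therefore give
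\begin{equation}\label{Zf}
\limsup_{N\to\infty}\int_I\E Z_f\dd E\le\|f\|_2^2\;\E\min\Bigl\{1,\sum_{|y|>m}Q_\cI(o,y)^2\Bigr\}.
\end{equation}
By Theorem \ref{thm:loc}, the right-hand side tends to zero as $m\to\infty$.

Fix $\delta\in(0,1)$. Choose finitely many such functions $f^i$, each supported in an interval of length $\delta$ inside $[-L-1,L+1]$, with $\max_if^i\ge1$ on $[-L,L]$. Suppose that no two of the points $N(\lambda_\alpha-E)$ in $[-L-1,L+1]$ are within distance $\delta$. If $\psi$ is an eigenvector as in the definition of $p_{N,m}(E)$, then $f_E^i(A)=c\,\psi\psi^*$ for some $i$ and some $c\ge1$. Hence
\[
Z_{f^i}\ge\sum_x|\psi(x)|^2\sum_{y:\,\dist(x,y)>m}|\psi(y)|^2\ge\varepsilon .
\]
By \eqref{Zf}, this case does not contribute to the double limit. By \eqref{poisson}, for $E$ uniform in $I$ the rescaled eigenvalues converge in law to a mixture of Poisson processes, which has no multiple points. So the integrated probability of a pair within distance $\delta$ tends to zero as $N\to\infty$ and then $\delta\to0$. \qed

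\section{Positivity of the intensity}\label{sec:pos}

To complete the proof of Theorem \ref{thm:poisson} we show that $\varrho>0$ almost everywhere in $\cI$. We use the following form of the Fourier decay theorem of Li.

\begin{theorem}[\cite{Li}]\label{thm:Li}
Consider a random element $\mathsf M$ of $\mathrm{SL}_2(\R)$ with $\E\|\mathsf M\|^s<\infty$ for some $s>0$, whose support generates a Zariski dense subgroup. Let $\nu$ be its stationary measure on $\R\cup\{\infty\}$. Then there is a $c>0$ such that $\int e^{\ii\xi x}\chi(x)\,\nu(\mathrm dx)=O(|\xi|^{-c})$ as $|\xi|\to\infty$, for every $\chi\in C_c^\infty(\R)$.
\end{theorem}

Let $g(E)=\lim_{\eta\downarrow0}(H-E-\ii\eta)^{-1}_{oo}$. The weak type $(1,1)$ inequality for Stieltjes transforms gives $t\,|\{E:|g(E)|>t\}|\le C$. Applying it to the restriction of $\mu_o$ to a small neighbourhood of a compact interval $J$, we also get
\[
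\limsup_{t\to\infty}t\,|\{E\in J:|g(E)|>t\}|\le C\mu_o(J).
\]
We take expectations, use Fatou's lemma, and differentiate with respect to $J$. This gives, for almost every $E$,
\begin{equation}\label{boole}
\liminf_{t\to\infty}t\,\P(|g(E)|>t)\le C\varrho(E).
\end{equation}

For almost every $E\in\cI$, the variable $g(E)$ is almost surely real by Theorem \ref{thm:loc}, and $\E|g(E)|^{1/2}<\infty$ by the weak type inequality. Fix such an $E\ne0$. Then
\begin{equation}\label{rde}
-1/g=E+g_1+\dots+g_\kappa ,
\end{equation}
where $\kappa$ is Poisson($d$) and the $g_i$ are the independent copies of $g$ associated with the children of $o$.

Let $\nu$ be the law of $g$ conditioned on $T$ being infinite. Under this conditioning, single out in \eqref{rde} the first child with infinitely many descendants. Its contribution has law $\nu$ and is independent of the sum $V$ of all the other terms, including $E$. So $\nu$ is stationary for the random M\"obius map $\mathsf M_V:x\mapsto-1/(x+V)$. We have $\E|V|^{1/2}<\infty$, and $V$ takes the values $v=E$ and $v'=E-1/E$ with positive probability. The maps $\mathsf M_v^{-1}\mathsf M_{v'}$ and $\mathsf M_{v'}\mathsf M_v^{-1}$ are nontrivial unipotents with fixed points $\infty$ and $0$. They generate a Zariski dense subgroup, so Theorem \ref{thm:Li} applies.

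Choose $0\le\chi\le1$ with $\chi\nu\ne0$. A sufficiently high convolution power of $\chi\nu$ has an integrable Fourier transform, and hence a continuous density. Taking further convolutions, we see that convolution powers of $\nu$ dominate positive multiples of Lebesgue measure on arbitrarily long intervals.

The law of $g$ also has atoms of both signs. A single vertex gives the value $-1/E$, and a star with $k>E^2$ leaves gives $-1/(E-k/E)$. By adding to \eqref{rde} a suitable number of children of one of these two types, we can translate a long interval so that it contains the origin in its interior. Thus the law of $-1/g$ dominates a positive multiple of Lebesgue measure near zero. The left-hand side of \eqref{boole} is therefore positive, and $\varrho(E)>0$. \qed

\end{document}
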